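# Matching Rules at Positive Temperature for Substitution, Linearly Repetitive and Cut-and-Project Tilings

Claude

*Autonomous unpublished manuscript*

**Abstract.** The theorems of Mozes, Goodman-Strauss and Vereshchagin provide matching rules for substitution tilings, on the understanding that the rules are never violated. In thermal equilibrium every rule is violated with positive density. We prove that the tilings of any planar substitution with finite local complexity, drawn on the square lattice, have matching rules that withstand this. At all sufficiently low temperatures, in every shift-invariant Gibbs state, almost every configuration displays a perfect substitution tiling outside a set of small density.

The same holds in every dimension $d\ge2$ for all polytopal cut-and-project subshifts with computable parameters. For linearly repetitive subshifts we obtain a complete answer: such rules exist if and only if the language of the subshift is decidable.

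## 1 Introduction

### 1.1 Local rules and temperature

Let $d\ge2$ and let $\Sigma$ be a finite alphabet. A *subshift* is a nonempty closed shift-invariant set $X\subset\Sigma^{\mathbb Z^d}$. Its *language* is the set of finite patterns occurring in its elements.

A *local rule* consists of a finite alphabet $\Sigma'$ of decorated letters, a projection $\pi:\Sigma'\to\Sigma$, and a finite list of *illegal* finite patterns over $\Sigma'$. A configuration without illegal patterns is *proper*. We say that the rule *enforces* $X$ if:

- **(E1)** every element of $X$ is the projection of a proper configuration;
- **(E2)** for every shift-invariant probability measure on proper configurations, almost every configuration projects into $X$.

Condition (E2) disregards exceptional configurations with infinite fault lines, as Goodman-Strauss does [GS, GS2]. If there is a rule with no exceptions at all, $X$ is called *sofic*.

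Now charge one unit of energy for each occurrence of an illegal pattern. A probability measure on $(\Sigma')^{\mathbb Z^d}$ is a *Gibbs measure at inverse temperature $\beta$* if, given the configuration outside any finite set, each filling of that set has probability proportional to $e^{-\beta\mathcal E}$. Here $\mathcal E$ counts the illegal occurrences meeting the set. Shift-invariant Gibbs measures always exist.

**Definition 1.** A local rule *enforces $X$ at positive temperature* if it satisfies (E1), (E2) and the following condition for some constants $\beta_0,K_0$.

- **(E3)** For every $\beta\ge\beta_0$ and every shift-invariant Gibbs measure $\mu$ at $\beta$, there is a measurable map $\omega\mapsto y(\omega)\in X$, defined almost everywhere and commuting with shifts, such that
$$\mu\{\omega:\pi(\omega_0)\ne y(\omega)_0\}\le K_0/\beta .$$

This is a statement of long-range order. Suppose that $X$ has a unique invariant measure $\nu$. Then $(X,\nu)$ is a factor of $\mu$. For every finite $S\subset\mathbb Z^d$, the distribution of the displayed letters on $S$ is within $K_0|S|/\beta$ of their distribution under $\nu$, however far apart the points of $S$ are.

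We consider three classes of subshifts.

**Example 1 (substitution tilings).** As in [V], a substitution $\tau$ is given by finitely many polygons, called prototiles, a number $\theta>1$, and a tiling of each $\theta$-fold enlarged prototile by translates of prototiles. Iteration produces *supertiles*. The *substitution tilings* are the tilings of the plane all of whose finite parts occur in supertiles. The tiles containing a given vertex form a *crown*. The substitution has *finite local complexity* (FLC) if supertiles contain finitely many crowns up to translation. In that case, after adding vertices and cloning prototiles, we may assume that all substitution tilings are side-to-side [V, Section 4].

We draw these tilings on the lattice following Sadun and Williams [SW]. The condition that every prototile closes up is a system of linear equations on the side vectors, with integer coefficients. So the side vectors can be perturbed to rational ones, and then scaled to integer ones. Triangulate the prototiles and extend the perturbation affinely. If it is small, this deforms every side-to-side tiling into a tiling with vertices in $\mathbb Z^2$, by a homeomorphism with a uniform bi-Lipschitz constant.

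In each unit square, record the forms and relative positions of the tiles overlapping it. The records of all substitution tilings form a subshift $X_\tau$. A record determines the original tiling up to translation. For a substitution on unit squares no deformation is needed, and $X_\tau$ is the usual substitution subshift.

**Example 2 (linear repetitivity).** A subshift is *linearly repetitive* if, for some integer $c$ and all $L$, each of its cubic patterns of side $cL$ contains all its cubic patterns of side $L$. Lagarias and Pleasants [LP] proposed this property as a model of perfectly ordered quasicrystals.

**Example 3 (cut-and-project subshifts).** Take a homomorphism $\alpha:\mathbb Z^d\to\mathbb R^k$ and a $\mathbb Z^k$-periodic tiling of $\mathbb R^k$ by lettered convex polytopes, finitely many modulo $\mathbb Z^k$. If no point $\varphi+\alpha v$ lies on the boundary of a polytope, write at each $v\in\mathbb Z^d$ the letter found at $\varphi+\alpha v$. The closure of the set of these configurations is a subshift. Its *parameters* are the entries of $\alpha$ and the coordinates of the vertices.

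### 1.2 The theorems of Mozes, Goodman-Strauss and Vereshchagin

Matching rules were constructed for rectangular substitutions by Mozes [Mo], and for a wide class of geometric substitutions by Goodman-Strauss [GS]. Developing the method of Fernique and Ollinger [FO], Vereshchagin [V] showed that FLC suffices in the plane.

There are related theorems for computable sequences of substitutions [AS], for substitutions on growing alphabets [CGPV], and for cut-and-project tilings with computable slope [FS]. All these results concern proper configurations, that is, zero temperature.

### 1.3 The Durand–Romashchenko–Shen construction

Durand, Romashchenko and Shen [DRS] built self-simulating tile sets that tolerate independent random holes. Gayral and Sablik [GaS] studied this kind of stability further. In their setting the distribution of errors is prescribed. In a Gibbs measure it is not: the probability of a set of errors depends on the number of ways to tile its complement.

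### 1.4 The Miękisz–Taati theorem

Whether non-periodic order survives heating is part of the quasicrystal problem, surveyed in [Mi2]. Gibbs measures with Thue–Morse order were obtained in [EM, EMZ] for interactions of infinite range. Miękisz and Taati [MT] constructed a finite-range model with quasicrystalline Gibbs measures in dimension four. These works exhibit particular ordered states. Here the order is prescribed in advance, and it must be present in all invariant states.

### 1.5 Our contribution

Put $D_n=\{0,\dots,2^n-1\}^d$. We use the following assumption, called SN for "short names".

> **SN.** There are an increasing polynomial $q$ with integer coefficients, a computable infinite bit sequence (the *advice*), and for each $n$ a surjection from $\{0,1\}^{q(n)}$ (the *names*) onto the set of $D_n$-patterns of $X$, for which the following task is solvable in time polynomial in $n$. Given $n$, the first $q(n+1)$ bits of advice, a name of a $D_{n+1}$-pattern and $u\in\{0,2^n\}^d$, find a name of the part of that pattern on $u+D_n$.

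No bound is imposed on the time needed to compute the advice. The assumption is close in spirit to the soficity criteria of [CGPV].

We prove the following.

1. Every subshift satisfying SN can be enforced at positive temperature (Theorem 1).
2. This applies to $X_\tau$ for every substitution with FLC, and to every cut-and-project subshift with computable parameters (Theorem 2(a,c)). For instance, it applies to the Penrose and chair tilings, and to quasiperiodic order with arbitrary computable frequencies in the plane.
3. A linearly repetitive subshift can be enforced at positive temperature if and only if it can be enforced at all, if and only if its language is decidable (Theorem 2(b)).

The main obstacle is that thermal errors act as a weak field favouring some patterns over others. In many substitution tilings the number of occurrences of a pattern in a region fluctuates by much more than the perimeter, and an arbitrarily weak field then destroys the order (compare [Mi]). So we cancel the field exactly, using two layers.

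- The first layer is an auxiliary *skeleton*, unrelated to $X$. It uses self-simulation and overlapping tiles as in [DRS]. Each level is hidden from the errors of the level below by secret sharing, an idea taken from the private circuits of Ishai, Sahai and Wagner [ISW].
- The second layer is a cellular automaton that reads the skeleton and prints an element of $X$. Its partition function does not depend on what it reads or prints. This is the familiar property of noisy automata behind [GKLM, MT]. It corrects its errors by von Neumann's majority voting [vN], repeated on all scales as in the work of Gács [Ga].

Our models are lattice models, and their proper configurations have positive entropy. We make no claim about perturbations of the energy, or about Gibbs measures that are not shift-invariant.

## 2 The skeleton

Fix $h=400$. Let $N=\operatorname{diag}(N_1,\dots,N_d)$, where the $N_i$ are sufficiently large integers. The elements of $\Pi=\mathbb Z^d/N\mathbb Z^d$ are called *positions*. We identify $\Pi$ with the box $\prod_i\{0,\dots,N_i-1\}$.

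### 2.1 Formulas and networks

Let $R$ be the ring of functions $\Pi\to\mathbb F_2$, and let $\chi_p\in R$ be the indicator of $p$. Fix a linear order on $\Pi$. We use the following additive maps $R\to R$:
$$(S_if)(p)=f(p-e_i),\quad (\mathrm{pre}\,f)(p)=\sum_{p'<p}f(p'),\quad (\mathrm{tot}\,f)(p)=\sum_{p'}f(p'),\quad (\mathrm{ev}\,f)(p)=f(0),$$
and one more additive map $\Lambda$, defined below.

A *formula* is built from variables and $0,1$ by addition, multiplication and these maps. For example, $f$ is of the form $\chi_p$ if and only if $\mathrm{tot}\,f=1$ and $f\cdot\mathrm{pre}\,f=0$.

A *network* is a finite graph of degree at most three whose edges, called *wires*, carry elements of $R$. Some wires, called *terminals*, have a free end. Each vertex imposes on its wires either no condition or one of
$$a=b+c,\quad a=bc,\quad a=b=c,\quad a=\lambda b,\quad a=0,\quad a=1,$$
where $\lambda$ is one of our additive maps.

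An *instruction* describes a piece of a network inside a unit cube: either some of the $2d$ sides are joined in pairs, or at most three sides are joined to one vertex. We regard it as a system of equations on values written on the sides, with unused sides carrying $0$. The number $T$ of instructions does not depend on $N$.

A *layout* is a map $L:\Pi\to\{1,\dots,T\}$. Given a layout, define $\Lambda\chi_p=\chi_{-L(p)e_1}$. For $N_1>T$ and $1\le t\le T$ we have
$$\mathrm{ev}\,S_1^t\Lambda\chi_p=\begin{cases}1,&L(p)=t,\\0,&L(p)\neq t.\end{cases}\tag{1}$$

### 2.2 The tile set $A$

A *brick* consists of an indicator $\chi_p$ and $2d$ side values satisfying instruction $L(p)$. Bricks at $v$ and $v+e_i$ *fit* if the position increases by $e_i$ and the values on their common side agree.

A *tile* is an array of fitting bricks indexed by $\{-h,\dots,h\}^d$. Its position is that of its central brick. Let $A$ be the set of tiles. We think of a tile placed at $v$ as *seeing* the bricks within distance $h$ of $v$. The *color* of a side is the part of the array also seen by the neighbour on that side. Adjacent tiles *match* if these colors agree. A color is a vector in $R^M$, where $M$ depends only on $d$. A tile is determined by its $2d$ colors.

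The statement "these $2d$ vectors are the colors of a tile" is a finite system of equations $F=0$ whose formulas $F$, as expressions, **depend neither on $N$ nor on $L$**. Indeed, it says that:

- the vectors agree on their overlaps;
- the first coordinate of every brick is an indicator;
- adjacent bricks fit;
- at every brick, each equation of each instruction $t$ holds after multiplication by the left side of (1).

Let $r$ bound the number of occurrences of variables in any of these formulas.

### 2.3 The choice of the layout

Write each coordinate of each of the $2d$ colors as a sum of $3r+1$ new variables, called *shares*. By distributivity and additivity, each $F$ becomes a sum $\sum_i F_i$ in which every term involves at most $r$ shares. Adding zero terms, we may assume that there are at least four terms. For each $F$ introduce a matrix $(m_{ij})$ of new variables with four columns, and replace $F=0$ by
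$$\sum_{j=1}^4m_{ij}=F_i\ \text{ for all }i,\qquad \sum_i m_{ij}=0\ \text{ for all }j.\tag{2}$$

Build a network that has the shares as terminals and the matrix entries as free sources, and that checks each equation of (2) separately. Every wire carries a function of one column of a matrix, or a function of one row and at most $r$ shares.

Draw this network in the unit cube with wires parallel to the axes. Apart from common ends, allow only transversal crossings of two wires. Let the shares of each color leave perpendicularly through interior points of the corresponding side, at the same places on opposite sides.

Now stretch the drawing by $N$ and round it to the lattice. This defines $L$. There is no circularity, since the drawing does not depend on $N$ or $L$.

A *window* is a lattice box with at most $4h$ sites in each direction. No point of the drawing lies on more than three wires. Hence, when all $N_i$ are large:

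- **(L1)** no window meets more than three wires of the network;
- **(L2)** within distance $8h$ of the boundary of the box there are only the straight final segments of terminals, and each of them is more than $8h$ away from the others and from all sides but its own.

We also assume that all $N_i\ge100h$.

### 2.4 Macrotiles

A *macrotile* is a tiling of the box $\Pi$ by matching tiles in which the tile at $p$ has position $p$. Its bricks form a solution of the network. By (L2), that solution also determines the bricks seen outside the box. So macrotiles correspond bijectively to solutions, and two adjacent macrotiles match if and only if their shares on the common side coincide.

**Lemma 1.**

(a) *The sums of the shares of a macrotile are the colors of a tile, which we say it represents. Every choice of shares whose sums are the colors of a tile extends to the same number $\kappa\ge1$ of macrotiles.*

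(b) *Choose uniformly a macrotile representing $a\in A$, and surround it by matching macrotiles. The distribution of the bricks in a fixed window meeting it does not depend on $a$.*

*Proof.* System (2) is solvable if and only if $\sum_iF_i=0$. In that case, for any row $i_0$ and column $j_0$, the entries outside that row and that column can be chosen freely and determine the rest. This proves (a).

By (L1) and (L2), the bricks in the window are determined by at most three wires of the chosen macrotile. These involve at most $3r$ shares, counting those in the terms $F_i$ of the rows involved. They involve at most three rows and three columns of each matrix. Choose $i_0$ and $j_0$ different from those rows and columns.

Each involved column is then a function of the free entries. Each involved row $i$ is a function of the free entries and $F_i$. The free entries are uniform and independent of the shares. Any $3r$ shares are uniform and independent, whatever $a$ is. This proves (b). ∎

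The set $A$ is nonempty, since there are no wires near the corners of the box. By (a), in any tiling with matching tiles we can replace the tiles by matching macrotiles that represent them. Iteration and compactness give a tiling of $\mathbb Z^d$ without mismatches.

**Lemma 2.** *Let $H$ be a lattice box with at most $h+1$ sites in each direction, and let $H^*$ be its $2h$-neighbourhood. Every tiling of $H^*\setminus H$ without mismatches extends uniquely to such a tiling of $H^*$.*

The proof is given in the Appendix.

## 3 The skeleton at low temperature

### 3.1 Patches

We work in $\mathbb R^d$, or in the torus $\mathbb T_\ell=\mathbb R^d/N^\ell\mathbb Z^d$ with $\ell\ge n+3$. The *$n$-distance* is given by the norm $\max_i|v_i|/N_i^n$. A *cell of order $n$* is a translate of $N^n[0,1]^d$ by any integer vector. Two such cells are *aligned* if they differ by a vector of $N^n\mathbb Z^d$. A *grid* is a class of aligned cells.

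A *patch of order $n$* is a set of cells of order $n$ with disjoint interiors, each carrying a tile, such that intersecting cells are aligned and cells with a common side match.

Let $U(P)$ be the open set not covered by a patch $P$. Its connected components are the *holes*. Link two points of $U(P)$ if their $(n+1)$-distance is less than $10$. The classes of the resulting equivalence relation are the *clusters*. A cluster is *small* if its $n$-diameter is at most $h$. A patch without small clusters is *reduced*.

**Repair.** Let $K$ be a small cluster. Take the open ball of $(n+1)$-radius $9$ about a point of $K$, and remove the closed bounding box of $K$. The remaining set is covered, and it is connected because $d\ge2$. So all cells meeting it belong to one grid.

Let $H$ be the smallest box of cells of this grid that contains $K$. It has at most $h+1$ cells in each direction. Discard all cells inside $H$ and fill $H$ by Lemma 2. Doing this for every small cluster gives a reduced patch $\widehat P$.

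**Composition.** The cells meeting a covered open box are aligned, and their positions increase by $e_i$ in direction $i$. They therefore determine a grid of order $n+1$, the *local grid*. Its cells inside the box are macrotiles.

Let $Q$ be reduced and $Y\supset U(Q)$. Let $Q^Y$ consist of the macrotiles of $Q$ at $(n+1)$-distance at least $3$ from $Y$, each carrying the tile it represents. By the preceding remark, $Q^Y$ is a patch of order $n+1$, and it covers all points at $(n+1)$-distance at least $4$ from $Y$. For any patch $P$ put
$$P^+=\widehat P^{\,U(\widehat P)}.$$

Let $x$ be any assignment of tiles to the sites, and let $F$ be any set of sites. Delete all sites that belong to $F$ or have a mismatched side. This gives a patch $P_0$ of order $0$. Define $P_{n+1}=P_n^+$.

A site is *$n$-good* if its $(n+1)$-distance from $U(P_n)$ is at least $10$. Repair and composition are local operations. Thus being $n$-good depends only on $(x,F)$ in a bounded neighbourhood of the site, whose size depends on $n$.

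**Proposition 1.** *There is a constant $K_1$ such that the following holds for all large $\beta$ and all $0\le\zeta\le e^{-\beta/2}$. Choose $(x,F)$ on $\mathbb T_\ell$ with probability proportional to $e^{-\beta\,\#\{\text{mismatches}\}}\zeta^{|F|}$. For each $n$ and all sufficiently large $\ell$, with probability at least $1-\exp(-\det N^{\ell-n})$, the fraction of sites that are not $n$-good is at most*
$$\theta_n=K_1(n+1)(2/3)^n/\beta .$$

### 3.2 The Renormalization Lemma

For the rest of this section we work on the torus. A *defect* $\delta$ of a patch of order $n$ is a hole together with its *collar*: the cells meeting the closure of the hole, with their tiles. Its *size* $|\delta|$ is the least number of closed boxes of $n$-diameter at most $h$ that cover the hole. Write $|P|$ for the total size of the defects of $P$, and $\#P$ for its number of cells. A cluster that is not small has total size at least $2$.

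An *$\varepsilon$-weight* is a function $w$ on defects, invariant under $\mathbb Z^d$, with $0\le w(\delta)\le\varepsilon^{|\delta|}$. Put $w(P)=\prod_\delta w(\delta)$. If these products are not all zero, a *$w$-random patch* is one chosen with probability proportional to $w(P)$.

We need a standard form of the cluster expansion. In the Appendix we derive it from the theorem of Kotecký and Preiss.

**Lemma 3.** *Let a finite graph have degrees less than $\Delta$, and let its vertices carry numbers $0\le a(j)\le a\le1/(e\Delta)$. For a set $S$ of vertices, let $\Xi(S)$ be the sum of $\prod_{j\in J}a(j)$ over all independent sets $J\subset S$. Then*
$$\log\Xi(S)=\sum_{\Gamma\subset S}\phi(\Gamma),\qquad|\phi(\Gamma)|\le(4e\Delta a)^{|\Gamma|},$$
*where $\Gamma$ ranges over nonempty connected sets and $\phi(\Gamma)$ depends only on the weighted subgraph induced on $\Gamma$.*

**Lemma 4 (Renormalization Lemma).** *There is $c>1$, independent of $n$ and $\ell$, with the following property. For every $\varepsilon$-weight $w$ of order $n$ with $\varepsilon\le c^{-n-1}$, there is a $(c^{n+1}\varepsilon^2)$-weight $w'$ of order $n+1$ such that:*

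(a) *for every patch $P$ there is a patch $P'$ with $|P'|\le|P|$ and $w'(P')\ge c^{-(n+1)|P|}w(P)$;*

(b) *a $w$-random patch $P$ and a $w'$-random patch $P'$ can be coupled so that $U(P')$ contains all points at $(n+1)$-distance less than $20$ from $U(\widehat P)$.*

*Proof.* Distances are $(n+1)$-distances unless stated otherwise. The letter $C$ denotes various numbers of the form $c_1^{n+1}$, where $c_1$ depends only on the skeleton. Taking $c$ large, we may assume that $C\varepsilon\le1/2$ for each of the finitely many $C$ below.

Two cells of order $n$ overlap if their lowest corners lie in the same half-open cell of a fixed grid. So each half-open cell offers at most $1+|A|\det N^n$ choices. Hence there are at most $C^s$ ways to place cells and tiles in a given union of $s$ boxes of bounded diameter. Also, at most $C$ holes meet a box of bounded diameter, since the sides of the cells meeting it lie in boundedly many hyperplanes.

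*Step 1: small clusters form a hard-core gas.*

A *speck* is a pair $j=(g,K)$, where $K$ is a small cluster of some patch and $g$ is the local grid at $K$ after repair. The speck determines the box $H$ used in the repair. Its *home* is the cell of $g$ containing the lowest corner cell of $H$. Distances to a speck are measured to $K$.

Join two distinct specks if they have the same grid and are at distance less than $10$. At most $C$ specks meet a box of bounded diameter, so the degrees of this graph are less than some $\Delta\le C$.

Let $Q$ be reduced and $U=U(Q)$. Let $S_Q$ be the set of specks $(g,K)$ at distance at least $10$ from $U$ for which $g$ is the local grid of $Q$ at $K$. Two members of $S_Q$ at distance less than $10$ have the same grid, and so are joined.

By the uniqueness in Lemma 2, each patch $P$ with $\widehat P=Q$ is obtained exactly once as follows. Choose an independent set $J\subset S_Q$. For each $(g,K)\in J$, replace the cells in $H$ so as to obtain a patch that leaves exactly $K$ uncovered there. Therefore
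$$\sum_{\widehat P=Q}w(P)=w(Q)\sum_J\prod_{j\in J}\psi_j(Q),$$
where $\psi_j(Q)\in[0,C\varepsilon]$ is the total weight of the possible replacements. It depends only on the tiles in $H$ and in the layer of cells around $H$. Thus it depends only on the bricks in a window meeting the home of $j$.

Call two reduced patches equivalent if they have the same $U$, the same $Q^U$, and the same cells and tiles outside $Q^U$. Both $w(Q)$ and $S_Q$ are constant on a class.

Choose $Q$ uniformly in its class. By Lemma 1(a), the shares on the sides between cells of $Q^U$ are independent for different sides, and uniform subject to their sums. Given the shares, the macrotiles are uniform and independent.

The homes of the specks in $J$ belong to $Q^U$ together with all their neighbours, and no two homes share a side. So their macrotiles are independent, and each is uniform among those representing its tile. By Lemma 1(b), the mean of $\psi_j$ is a number $a(j)\le C\varepsilon$ that depends only on $j$ and is invariant under $\mathbb Z^d$. Thus
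$$\sum_Pw(P)=\sum_{Q\text{ reduced}}w(Q)\,\Xi(S_Q).\tag{3}$$
This identity also holds when we fix the set $U(\widehat P)$ on the left and the same set $U(Q)$ on the right.

*Step 2: removing the free energy of the gas.*

Apply Lemma 3 to the graph of all specks, so that $|\phi(\Gamma)|\le(C\varepsilon)^{|\Gamma|}$. At most $(e\Delta)^i$ connected sets of $i$ specks contain a given speck. For a cell $z$ of order $n+1$ put
$$f=\sum_{j\text{ with home }z}\ \sum_{\Gamma\ni j}\frac{\phi(\Gamma)}{|\Gamma|}.$$
Then $|f|\le C\varepsilon\le1$. All cells of order $n+1$ are integer translates of one another, so $f$ does not depend on $z$ or on its grid.

Let $\eta(\Gamma)\in[-1,1]$ be the indicator of $\Gamma\subset S_Q$ minus the fraction of members of $\Gamma$ whose homes are in $Q^U$. Then
$$\log\Xi(S_Q)=f\cdot\#Q^U+\sum_\Gamma\eta(\Gamma)\phi(\Gamma).$$

Let $b(\Gamma)\le C|\Gamma|$ be the number of holes of $Q$ at distance less than $10$ from $\Gamma$. If $b(\Gamma)=0$, then $\eta(\Gamma)=0$. Indeed, the local grid is then constant along the connected set $\Gamma$. If it equals the grid of $\Gamma$, both terms of $\eta(\Gamma)$ are $1$. Otherwise both are $0$.

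We make the remaining terms nonnegative by a standard device (see [DKS]). For a defect $\delta$, let $t(\delta)$ be the sum of $|\phi(\Gamma)|$ over all $\Gamma$ at distance less than $10$ from its hole. Then $t(\delta)\le C\varepsilon|\delta|\le|\delta|$. For $b(\Gamma)\ge1$ put
$$\gamma(\Gamma)=\exp\big(b(\Gamma)|\phi(\Gamma)|+\eta(\Gamma)\phi(\Gamma)\big)-1,$$
so that $0\le\gamma(\Gamma)\le(C\varepsilon)^{|\Gamma|}$. Expanding the product of the numbers $1+\gamma(\Gamma)$ gives
$$w(Q)\,\Xi(S_Q)=\sum_{\mathcal G}e^{f\cdot\#Q^U}\prod_\delta w(\delta)e^{-t(\delta)}\prod_{\Gamma\in\mathcal G}\gamma(\Gamma).\tag{4}$$
Here $\mathcal G$ ranges over all families of connected sets with $b(\Gamma)\ge1$. All terms are nonnegative.

*Step 3: the new weight.*

Given $(Q,\mathcal G)$, let $Y$ be the open $20$-neighbourhood of the union of $U$ and all specks occurring in $\mathcal G$. Put $P'=Q^Y$.

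Each cluster of $Q$ lies in one component of $Y$. So does each $\Gamma\in\mathcal G$, together with the holes counted by $b(\Gamma)$. The open $3$-neighbourhood of $Y$ is contained in $U(P')$. A point of $U(P')\setminus Y$ lies in a macrotile of $Q$ at distance less than $3$ from $Y$, and the interior of that macrotile is also contained in $U(P')$. It follows that:

> (∗) Every hole of $P'$ contains a whole cluster of $Q$, and lies within distance $24$ of the old holes and the specks of $\mathcal G$ that it contains.

The *content* of a defect $\delta'$ of $P'$ consists of the cells of $Q$ in the closure of its hole, with their tiles, and the members of $\mathcal G$ lying in the hole. The content determines the old defects in the hole, the numbers $\gamma(\Gamma)$ for its members, and the part of $Y$ in the hole. It also determines the number $\iota$ of cells of $Q^U$ in the hole. Next to the collar, it consists of whole macrotiles aligned with the collar. Call a content *possible* for $\delta'$ if it arises in this way from some pair $(Q,\mathcal G)$.

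Conversely, take any patch $P'$ of order $n+1$ and a possible content for each of its defects. Fill the cells of $P'$ with macrotiles that represent their tiles and match each other and the contents. We claim that the result is a pair $(Q,\mathcal G)$ that yields $P'$.

Indeed, two different contents can touch only at points of a common collar cell, so they are aligned there. Their macrotiles have no common side, since such a side would join the two holes. Hence $Q$ is a patch. The open $3$-neighbourhood of each part of $Y$ stays in its own hole. So clusters from different contents do not merge, $Q$ is reduced, and the cells of $P'$ are at distance at least $3$ from $Y$. Finally, every macrotile inside a hole is at distance less than $3$ from the part of $Y$ in that hole. This proves the claim.

Let $\kappa_1=|R|^{3rM}$ be the number of ways to split a color into shares. Let $\sigma(\delta')$ be the number of sides of collar cells that face the hole. By Lemma 1(a), the number of fillings above is
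$$\kappa^{\#P'}\,\kappa_1^{\,d\,\#P'-\sum\sigma(\delta')/2}.$$
Measuring volume in cells of order $n+1$, we have $\#P'=\det N^{\ell-n-1}-\sum\operatorname{vol}(\delta')$. Put $\lambda=\kappa\kappa_1^de^f$ and define
$$w'(\delta')=\lambda^{-\operatorname{vol}(\delta')}\kappa_1^{-\sigma(\delta')/2}\sum_{\text{possible contents}}e^{f\iota}\prod_\delta w(\delta)e^{-t(\delta)}\prod_\Gamma\gamma(\Gamma).\tag{5}$$
This function is invariant under $\mathbb Z^d$. The sum of the terms of (4) over all pairs $(Q,\mathcal G)$ yielding $P'$ equals $\lambda^{\det N^{\ell-n-1}}w'(P')$.

Choose $(Q,\mathcal G)$ with probability proportional to its term in (4). Then $P'$ is $w'$-random. By the remark after (3), $U(Q)$ has the distribution of $U(\widehat P)$ for a $w$-random $P$. Since $U(P')\supset Y$, this proves (b).

*Step 4: estimates.*

For a possible content put $s=\sum|\delta|+\sum|\Gamma|$. By (∗), $s\ge2$, and the new hole is covered by at most $s$ closed boxes of diameter $50$, each meeting it.

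The hole is connected, so the intersection graph of these boxes is connected. A walk around a spanning tree lists them in a sequence of at most $2s$ terms in which consecutive boxes intersect. Any eight consecutive boxes lie in a box of diameter $400=h$. Hence
$$|\delta'|\le\lceil s/4\rceil\le s/2 .$$

The numbers $\operatorname{vol}(\delta')$, $\sigma(\delta')$ and $\iota$ are at most $2d\cdot50^ds$. So this content contributes at most $(C\varepsilon)^s$ to (5).

For given $\delta'$ and $s$ there are at most $C^s$ choices of cells and tiles. The hole contains at most $C_1s$ specks, with $C_1$ of the same form as $C$. For $\xi=1/(2e\Delta C_1)$, summing over the families in the hole gives
$$\sum_{\mathcal G}\xi^{\sum|\Gamma|}\le\exp\Big(C_1s\sum_{i\ge1}(e\Delta\xi)^i\Big)\le e^s.$$
So at most $(e/\xi)^s\le C^s$ families have $\sum|\Gamma|\le s$. Altogether,
$$w'(\delta')\le\sum_{s\ge2|\delta'|}(C\varepsilon)^s\le(2C^2\varepsilon^2)^{|\delta'|},$$
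which is the required bound for large $c$.

To prove (a), take $Q=\widehat P$ and $\mathcal G=\varnothing$. Then $w(Q)\ge w(P)$ and $|P'|\le|Q|\le|P|$. Keeping only the corresponding content in each sum (5) gives $w'(P')\ge C^{-|P|}w(Q)$. ∎

### 3.3 Proof of Proposition 1

The patch $P_0$ is $w_0$-random for the following weight. Fill the hole of $\delta$ with tiles matching the collar, and choose $F$ in it so that every site of the hole has a mismatch or lies in $F$. Let $w_0(\delta)$ be the total weight of all such choices.

A mismatch accounts for only two sites. So a hole with $i$ sites has weight at most $(2|A|e^{-\beta/2})^i$. For large $\beta$, therefore, $w_0$ is an $\varepsilon_0$-weight with $\varepsilon_0=e^{-\beta/3}$.

Put $\varepsilon_n=\varepsilon_0^{(3/2)^n}$. For large $\beta$ we have $c^{n+1}\varepsilon_n^{1/2}\le1$ for all $n$. Lemma 4 then gives $\varepsilon_n$-weights $w_n$ and coupled $w_n$-random patches $Q_n$, with $Q_0=P_0$.

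We claim that $U(P_n)\subset U(Q_n)$. Assume this for $n$. A small cluster of $Q_n$ meets $U(P_n)$ in a small cluster of $P_n$ or not at all. Hence $U(\widehat P_n)\subset U(\widehat Q_n)$. Now $U(P_{n+1})$ lies in the $4$-neighbourhood of the first set, while $U(Q_{n+1})$ contains the $20$-neighbourhood of the second. This proves the claim.

Fix $n$, put $V=\det N^{\ell-n}$, and let $\ell\to\infty$. Wrap a box tiled without mismatches around the torus. Mismatches occur only along the seams, so we obtain a patch of order $0$ with size $o(V)$ and weight at least $e^{-o(V)}$. By Lemma 4(a), applied $n$ times, $\sum_Qw_n(Q)\ge e^{-V}$ for large $\ell$.

The number of patches of order $n$ is at most $(1+|A|\det N^n)^V\le e^{c_2(n+1)V}$ for a constant $c_2$. Consequently,
$$\Pr(|Q_n|\ge s)\le e^{(c_2(n+1)+1)V}\varepsilon_n^{\,s}=e^{-V}\qquad\text{for }s=\frac{(c_2(n+1)+2)V}{(3/2)^n\beta/3}.$$
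At most $22^d\det N^{n+1}\,|Q_n|$ sites are not $n$-good, out of $V\det N^n$. The proposition follows. ∎

## 4 Under SN assumption

**Theorem 1.** *Let $d\ge2$. Every subshift $X\subset\Sigma^{\mathbb Z^d}$ satisfying SN can be enforced at positive temperature.*

We use the skeleton with $N=\operatorname{diag}(B,\dots,B,B^2)$, where $B=2^m$ and $m$ is chosen last. The last coordinate is called vertical. The construction has four steps.

1. We give each pattern on a cell of order $n$ a short description, from which descriptions of its parts can be computed.
2. We express this computation by a fixed formula in operations on words of length $2^n$.
3. We define an automaton $\Phi_n$ on cells of order $n$ that uses these operations.
4. We program the automata so that $\Phi_n$ simulates $\Phi_{n+1}$ despite small clusters, and passes descriptions down.

### 4.1 Descriptions

The cube $D_{2mn}$ splits into $B^{n(d-1)}$ vertical columns, each shaped like a cell of order $n$. A *description of order $n$* is a bit string with three parts:

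- a string of $q(2mn)$ bits, called its copy of the advice;
- a name of a $D_{2mn}$-pattern;
- the number of a column.

It *denotes* the pattern in that column. Every pattern of $X$ on a cell of order $n$ has a description.

The *child* at position $p\in\Pi$ of a description of order $n+1$ is computed as follows. First run a fixed program generating the advice for $n$ steps. Overwrite the beginning of the copy with the bits it has printed.

The cell of order $n$ at position $p$ in the given column is a column of one dyadic subcube of side $B^{2n}$. Obtain a name for this subcube by $2m$ calls to the algorithm in SN, using the copy as advice. Record the new column number and truncate the copy. In case the copy is wrong, we stop each call at its time bound and force its output to have the right length.

**Lemma 5.** *Suppose that $a_n$ is a child of $a_{n+1}$ for all $n\ge n_0$. Then each $a_n$ denotes the corresponding part of the pattern denoted by $a_{n+1}$.*

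*Proof.* Any given bit of the advice is written correctly at all sufficiently large orders. A correct bit stays correct in children for as long as it is kept. Hence all the copies are correct, and so are all the calls. ∎

### 4.2 Operations on words

The child is computed in time polynomial in $m(n+1)$ by a one-tape Turing machine that does not depend on $m$. The machine finds the description at the beginning of a data track, possibly followed by irrelevant bits. It finds $m$, $p$, and a row of $n+1$ marks on other tracks. It never moves left of the start, and it leaves the child at the beginning of the data track.

Take $m$ so large that, for all $n$, its running time and input length are less than $B2^n$.

An element of $R$ has $B^{d+1}$ bits. So it can encode a segment of $B$ tape squares, including a possible head. We let $0$ encode the blank segment, and we keep the data track in $B$ fixed bits.

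A *word of order $n$* is an element of $R^{2^n}$. A word of order $n+1$ is thus a pair of words of order $n$. We identify an element of $R$ with the constant word. We use the following operations on words.

- The operations $0,1,+,\times,S_1,\mathrm{ev},\Lambda'$ act letter by letter. The additive map $\Lambda'$ is defined in Section 4.3.
- The constant $\mathrm{num}_n$ encodes the tape with a start sign and $n+1$ marks.
- Choose $g:R^2\to R$ so that applying it to all pairs of consecutive segments of such a tape adds one mark. The $i$th letter of $\mathrm{inc}_n(u,v)$ is $g(v_{i-1},v_i)$, where $v_0$ means the last letter of $u$.
- The operation $\mathrm{init}(a,b,\chi_p)$ acts letter by letter. It forms a segment with the data bits of $a$ and the marks of $b$. If $b$ has the start sign, it also writes $m$, $p$ and the head in its initial state. On other arguments it is defined arbitrarily.
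- There is a one-dimensional cellular automaton of radius one on $R$ that performs $B$ steps of the machine at each step. Apply it $2^n$ times to the concatenation $uvw$. The resulting middle word is $\mathrm{run}_n(u,v,w)$.

If the data track of $u$ begins with a description of order $n+1$, then the data track of
$$\mathrm{child}_n(u,\chi_p)=\mathrm{run}_n\big(0,\mathrm{init}(u,\mathrm{num}_n,\chi_p),0\big)\tag{6}$$
begins with its child at $p$.

**Lemma 6.** *Each operation of order $n+1$ is expressed, on pairs, by formulas in the operations of order $n$. These formulas do not depend on $n$ or $m$.*

*Proof.* This is clear for operations acting letter by letter. Further,
$$\mathrm{num}_{n+1}=(\mathrm{inc}_n(0,\mathrm{num}_n),0),\qquad\mathrm{inc}_{n+1}\big((u',u''),(v',v'')\big)=\big(\mathrm{inc}_n(u'',v'),\mathrm{inc}_n(v',v'')\big).$$
Finally, let $a_1,\dots,a_6$ be the halves of the arguments of $\mathrm{run}_{n+1}$. Put $b_i=\mathrm{run}_n(a_{i-1},a_i,a_{i+1})$ for $2\le i\le5$. The result is $(\mathrm{run}_n(b_2,b_3,b_4),\mathrm{run}_n(b_3,b_4,b_5))$. ∎

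### 4.3 The automata and the local rule

The *predecessors* of a cell are the $3^{d-1}$ aligned cells of the layer below that touch it. The *state* of a cell of order $n$ consists of six words of order $n$: four *registers*, and two words called $\mathrm{next}$ and $\mathrm{current}$. The *input* of a cell is the bottom color of its tile. The input includes the central brick, and in particular $\chi_p$, where $p$ is the position of the tile.

A *command* specifies each of the six words as a copy of an available word, or as one operation applied to available words. The available words are those of the predecessors and the coordinates of the input. The number $T'$ of commands does not depend on $n$ or $m$.

In the next subsection we choose a *program* $L':\Pi\to\{1,\dots,T'\}$. The rule $\Phi_n$ says that a cell of order $n$ with position $p$ obeys command $L'(p)$.

Put $\Lambda'\chi_p=\chi_{-L'(p)e_1}$ and assume $B>T'$. As in (1), the state prescribed by $\Phi_n$ is
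$$\sum_{t=1}^{T'}(\mathrm{ev}\,S_1^t\Lambda'\chi_p)\cdot(\text{the result of command }t).$$
By Lemma 6, $\Phi_{n+1}$ is therefore computed by a circuit of operations of order $n$. As a graph with named operations, this circuit does not depend on $n$, $m$ or $L'$.

The *description of a cell* of order $n$ with position $p$ is the one at the beginning of the data track of $\mathrm{child}_n(\mathrm{current},\chi_p)$.

We can now state the local rule.

> A decorated letter is a tile together with a state of order $0$. Its projection is the letter denoted by its description. The illegal patterns are the pairs of adjacent sites with mismatched tiles, and the patterns on a site and its predecessors that violate $\Phi_0$.

### 4.4 The program

A macrotile sends nine copies of its state of order $n+1$ through its top side. It contains nine *main circuits*. Each of them does the following.

1. It receives all nine copies of the state of each predecessor and takes their bitwise majority. Majority is a polynomial over $\mathbb F_2$.
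2. It reads the shares on the bottom terminals of the skeleton and adds them, obtaining the input of the macrotile.
3. It computes $\Phi_{n+1}$ and sends up one copy of the result.

A tenth circuit reads the input in the same way and takes the output of the first main circuit. From these it computes the description of the macrotile by (6), at order $n+1$. This description fits in the first half of the resulting word.

We use gates with at most three inputs, and forks with two outputs. Draw the circuits of all macrotiles in $\mathbb R^d$, periodically under $\mathbb Z^d$, as follows.

- Each reading of a share is a separate vertex on the final segment of the corresponding skeleton terminal.
- All other vertices lie higher, in the lower half of the unit cube, at distinct heights compatible with the order of computation.
- The outputs of the main circuits rise vertically through the upper half. The forks distributing them lie in the cube directly above.
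- Every wire is a strictly rising polygonal arc. It stays in the smallest box of unit cubes that contains its ends.

In general position, no point lies on more than four wires.

Now stretch the drawing by $N$. The horizontal displacement of a wire per layer becomes $O(1/B)$. So, for large $m$, each wire rounds to a path in which every cell is a predecessor of the next. Also, no window meets more than four wires. Give each wire passing through a cell its own register. The commands copy values along these paths and perform the gates. Unused registers are set to $0$.

The tenth circuit writes the first half of its result into the word $\mathrm{next}$ of one cell. Higher cells of the macrotile copy $\mathrm{next}$ from the predecessor closest to the column of that cell. Since $B^2/2>B$, the value reaches the whole top layer. Elsewhere $\mathrm{next}$ is $0$.

In the bottom layer of a macrotile, $\mathrm{current}$ copies $\mathrm{next}$ from the cell directly below. In the other layers it copies $\mathrm{current}$ from the cell directly below. This defines $L'$.

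We fix $m$ large enough for all the requirements above and those of Section 2.

### 4.5 Correctness of the construction

A *run* on a patch of order $n$ is an assignment of states that obeys $\Phi_n$ at every cell whose predecessors all belong to the patch.

Given a run on $P$, give zero states to the cells inserted by repair. Then assign to each cell of $P^+$ the bitwise majority of the nine copies in its top layer.

**Lemma 7 (Simulation Lemma).**

(a) *This assignment is a run on $P^+$.*

(b) *Let $z\in P^+$ be at $(n+1)$-distance at least $4$ from $U(P)$. In the macrotile directly above $z$, the description of the cell with position $p$ is the child at $p$ of the description of $z$.*

*Proof.* (a) Let $z$ and its predecessors belong to $P^+$. Consider their circuits and the wires feeding these circuits from the top layers just below. All of them lie in the $5^d$ macrotiles around $z$.

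This region has diameter $5$ and is at distance at least $1$ from $U(\widehat P)$. Distinct clusters are at distance at least $10$. So the region meets at most one repair box enlarged by a layer of cells. Call this window $W$. All cells of the region outside $W$ obey their commands, with the inputs they have in $\widehat P$.

Suppose first that $W$ is absent or misses the layer of macrotiles containing $z$. Then all nine main circuits of $z$ receive exactly the copies that define the states of its predecessors. All of them compute the correct result.

Suppose now that $W$ meets that layer. Then it misses the lower half of the preceding layer of macrotiles and everything below. So each predecessor of $z$ produces nine equal copies, whatever it received.

At most four wires meet $W$. Hence at least five copies from each predecessor are intact in its top layer, and their common value is its state. For the same reason, at least five of them are intact at the entrance of each main circuit of $z$. At least five main circuits of $z$ avoid $W$ together with their output wires. These deliver the correct result, so the majority is correct.

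(b) No repair affects the cells involved. So the nine outputs of $z$ coincide, and the tenth circuit computes the description of $z$. It is copied into $\mathrm{current}$ throughout the macrotile above. Now apply (6). ∎

**Proof of (E3).** Let $\mu$ be a shift-invariant Gibbs measure. For a configuration $\omega$, let $x$ be its tile layer, and let $F$ be the set of sites violating $\Phi_0$. Form the patches $P_n$ of Section 3.1. The states of $\omega$ are a run on $P_0$, so Lemma 7 gives a run on every $P_n$.

We first show that, for large $\beta$,
$$\mu(\text{the origin is not }n\text{-good})\le\theta_n.\tag{7}$$

Consider the following reference measure on the box $N^\ell[0,1)^d$. Weigh a configuration by $e^{-\beta\mathcal E}$, where $\mathcal E$ counts the mismatches on the torus, together with the violations of $\Phi_0$ when all states outside the box are zero.

Fix $x$ and choose the states layer by layer. At each site exactly one state obeys $\Phi_0$, and $|R|^6-1$ states violate it. So $(x,F)$ has exactly the distribution in Proposition 1, with $\zeta=(|R|^6-1)e^{-\beta}$. For large $\beta$ this is at most $e^{-\beta/2}$.

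For any boundary condition, the true energy differs from $\mathcal E$ by at most a constant times the boundary area. Therefore, for fixed $\beta$ and $n$, the marginal of $\mu$ on the box has density at most $\exp(o(\det N^{\ell-n}))$ with respect to the reference measure. The exceptional event of Proposition 1 thus has $\mu$-probability tending to $0$.

Being $n$-good is a local property. So it has the same meaning on the torus and in $\mathbb Z^d$, except at a vanishing fraction of the sites. Taking expectations and using the invariance of $\mu$, we obtain (7).

Put $K_0=\beta\sum_n\theta_n$, which is finite and independent of $\beta$. By the Borel–Cantelli lemma, almost surely every site is $n$-good for all large $n$.

Suppose the origin is $n$-good for all $n\ge n_0$. For these $n$, the cells of $P_n$ near the origin belong to one grid $g_n$. The cells of $P_{n+1}$ near the origin are macrotiles of $P_n$, so $g_n$ refines $g_{n+1}$. For $n<n_0$ define $g_n$ by refinement. Any other site gives the same grids, since two fixed sites are close at large orders. Hence $g_n$ commutes with shifts, and so it is uniformly distributed.

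Let $v_0$ be the unit cell at the origin. Let $v_{n+1}$ be the cell of $g_{n+1}$ directly below the one containing $v_n$. By induction, $v_n$ lies within $n$-distance $3$ of the origin. So for $n\ge n_0$ we have $v_n\in P_n$, and by Lemma 7(b) its description is a child of the description of $v_{n+1}$.

The boxes
$$G_n=v_n+(N+N^2+\dots+N^n)e_d$$
increase, and $G_n$ sits in $G_{n+1}$ at the position used for this child. Write on $G_n$ the pattern denoted by the description of $v_n$, for each $n\ge n_0$. By Lemma 5, these patterns of $X$ extend one another.

The place of the origin in $G_n$ is uniformly distributed. So the increasing boxes $G_n$ almost surely exhaust the space, and the patterns define an element $y(\omega)\in X$. Any other site lies in $G_n$ for all large $n$, and then it leads to the same cells $v_n$. Hence $y$ commutes with shifts.

If the origin is $n$-good for all $n\ge0$, then $y(\omega)_0=\pi(\omega_0)$. By (7), this has probability at least $1-K_0/\beta$.

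**Proof of (E2).** In a proper configuration no $P_n$ has holes. The same argument shows that $\pi(\omega)=y(\omega)\in X$ almost surely, for any invariant measure on proper configurations.

**Proof of (E1).** Let $y\in X$. Take a description of its pattern on a cell of order $n+1$ centered at the origin, with a correct copy of the advice.

Tile the space by matching cells of order $n$. Choose a layer of cells that is the top layer of macrotiles. Give its cells any states having this description in $\mathrm{next}$, and compute all higher layers by $\Phi_n$. In a macrotile just above the initial layer, the cells then have the children of our description.

Now replace the cells by matching macrotiles of cells of order $n-1$. In the top layer of each initial cell write nine copies of its state, filling the other words arbitrarily. Compute all higher layers by $\Phi_{n-1}$. Continue down to order $0$.

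There are no errors. So each automaton reproduces the preceding one and passes descriptions down, as in Lemma 7. We obtain a configuration on a half-space that has no illegal patterns and displays the chosen pattern of $y$. Shift it so that this pattern is in its original place, and let $n\to\infty$. Any limit point is proper and projects to $y$.

Theorem 1 is proved. ∎

## 5 Substitution, linearly repetitive and cut-and-project tilings

**Theorem 2.**

(a) *For every planar substitution $\tau$ with FLC, the subshift $X_\tau$ can be enforced at positive temperature.*

(b) *For a linearly repetitive subshift $X$ in dimension $d\ge2$, the following are equivalent:*

1. *$X$ can be enforced by a local rule;*
2. *the language of $X$ is decidable;*
3. *$X$ can be enforced at positive temperature.*

*In particular, all three hold if $X$ is sofic.*

(c) *Every cut-and-project subshift with computable parameters in dimension $d\ge2$ can be enforced at positive temperature.*

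Items (a) and (b) rest on the following lemma.

**Lemma 8.** *Let $X$ have a decidable language. Assume that, for some integer $c$ and every $L$, there are $c$ cubic patterns of $X$ of side $cL$ that together contain all its cubic patterns of side $L$. Then $X$ satisfies SN.*

*Proof.* For $L=2^{n+1}$, find such a list $\mathcal W_n$ by exhaustive search. A name of a $D_n$-pattern is its location in $\mathcal W_n$: an index and an offset, of $O(n+1)$ bits in all. Strings that are not locations stand for the first location.

Consider the cubes of side $2^{n+1}$ that lie in members of $\mathcal W_{n+1}$ and have their corners in $2^n\mathbb Z^d$. There are boundedly many of them. For each one, the advice lists a location of its pattern in $\mathcal W_n$. This is computable and takes $O(n+1)$ bits for each $n$.

Every cube of side $2^n$ in a member of $\mathcal W_{n+1}$ lies in one of these cubes. So a location of its pattern in $\mathcal W_n$ is found by one lookup and an addition of offsets. Finally, pad the names to the required polynomial length. ∎

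*Proof of Theorem 2.* (a) We use two facts from [V, Lemmas 1 and 3]. First, every substitution tiling is the decomposition of a substitution tiling. Second, under FLC there is $\varepsilon>0$ such that, in any substitution tiling, every set of diameter less than $\varepsilon$ is covered by one crown.

Let $\mathcal C$ be the finite set of crowns that occur in substitution tilings of the plane. By these facts and the bi-Lipschitz bound, every $L\times L$ pattern of $X_\tau$ occurs in the drawing of $\tau^nC$ for some $C\in\mathcal C$. Here $n$ can be taken to be a computable function of $L$ with $\theta^n=O(L)$. For example, take the first $n$ for which the drawing of a fixed supertile $\tau^n\alpha$, with $\alpha$ a tile of some $C\in\mathcal C$, has diameter greater than a suitable integer multiple of $L$.

Conversely, each $\tau^nC$ is part of a substitution tiling. Its drawing therefore lies in a square pattern of $X_\tau$ of side $O(L)$. This gives the lists required in Lemma 8.

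All these patches are side-to-side. So the drawing of $\tau^nC$ can be computed from finite data: the list $\mathcal C$, the combinatorial subdivisions of the prototiles and their sides, and the integer side vectors. The $L\times L$ patterns of $X_\tau$ are exactly those covered by these drawings. Hence the language is decidable. Apply Lemma 8 and Theorem 1.

(b) Lemma 8 and Theorem 1 give $2\Rightarrow3$, and $3\Rightarrow1$ is trivial.

Assume 1. We claim that a pattern $w$ belongs to the language if and only if, for some $L$, it occurs in the projection of every cube of side $L$ without illegal patterns.

The "if" part follows from (E1). For the converse, suppose that no $L$ works. By compactness there is a proper configuration whose projection avoids $w$. Its orbit closure carries an invariant measure, so by (E2) some element of $X$ avoids $w$. By repetitivity, $w$ is not in the language.

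The claim shows that the language is enumerable. To list all patterns of side $L$, wait for one pattern of side $cL$ and take its parts. Thus the language is decidable.

(c) We verify SN. Take finitely many facets representing all facets modulo $\mathbb Z^k$. Let $f_1,\dots,f_J$ be affine functions with computable coefficients that define their hyperplanes, together with the $k$ coordinate functions. Fix a large integer $c$. The *walls* of order $n$ and direction $j$ are the hyperplanes
$$\{\varphi: f_j(\varphi+\alpha v+z)=0\},\qquad v\in D_n,\quad z\in\mathbb Z^k,\quad\|z\|_\infty\le c2^n .$$
They cut $(0,1)^k$ into open *chambers*. For large $c$, the $D_n$-pattern defined by $\varphi$ is constant on each chamber, and the patterns so obtained are exactly the $D_n$-patterns of $X$.

Name a chamber by the nearest walls on its two sides in each direction, where these exist. This takes $O(n+1)$ bits. All other strings stand for a default chamber, whose name is in the advice.

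Let $Q$ be a chamber of order $n+1$, and let $u\in\{0,2^n\}^d$. Because of the coordinate walls, $Q+\alpha u+z_0\subset(0,1)^k$ for an integer vector $z_0$ with $\|z_0\|_\infty\le c2^n$. This translate meets no wall of order $n$, since such a wall pulls back to a wall of order $n+1$. So it lies in one chamber of order $n$, and that chamber gives the required part of the pattern.

To check a name and to find this chamber, it is enough to solve three tasks:

1. decide whether a bounded number of strict inequalities given by walls have a common solution;
2. find $z_0$, by binary search;
3. find the nearest wall of a given order and direction on a given side of a translated wall.

The first two tasks need only the signs of integer polynomials in the entries of $\alpha$ and the coefficients of the $f_j$. These polynomials have bounded degree and coefficients of $O(n+1)$ bits. In the third task we optimize a linear function of $(v,z)$ over a box, subject to one linear inequality. Every comparison in that problem is a sign of the same kind.

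Let $\xi$ be the fixed finite vector of all monomials that can occur. For each $n$, the advice contains an integer vector $\tilde\xi$ such that $\langle a,\tilde\xi\rangle$ and $\langle a,\xi\rangle$ have the same sign for every integer vector $a$ of the relevant size. Such sign-preserving replacements were used by Frank and Tardos [FT].

A suitable $\tilde\xi$ with $O(n+1)$ bits exists by Cramer's rule, since the sign conditions form a solvable homogeneous linear system in a fixed number of unknowns. It can be found by search. Indeed, $\xi$ is computable, and the search program may contain a basis of the lattice of integer relations among its coordinates. This makes all the signs decidable.

With $\tilde\xi$ in place of $\xi$, the first two tasks become integer arithmetic. The third becomes an integer linear program in $d+k$ variables. By Lenstra's theorem [Le], integer linear programs in a fixed number of variables are solvable in polynomial time. Hence SN holds, and Theorem 1 applies. ∎

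## A Appendix

*Proof of Lemma 2.* Let $w$ be a site seen from $H$. The sites that see $w$ form a cube $Q_w\subset H^*$ with $2h+1$ sites in each direction.

The set $Q_w\setminus H$ is nonempty and connected. Indeed, in every direction at least one extreme layer of $Q_w$ misses $H$. Every site of $Q_w\setminus H$ lies in a whole layer that misses $H$. Layers in different directions intersect, and $d\ge2$.

So all the given tiles that see $w$ agree on the brick at $w$. For adjacent $w,w'$, the box $Q_w\cap Q_{w'}$ is too large to lie in $H$. Hence some given tile sees both bricks, and they fit. These bricks define matching tiles in $H$.

In any extension, all tiles of $Q_w$ agree at $w$. So the extension is unique. ∎

*Proof of Lemma 3.* We use the theorem of Kotecký and Preiss [KP] in the following form. For complex numbers $|a(j)|\le1/(e\Delta)$, the function $\Xi(S)$ has no zeros, and its analytic logarithm satisfies $|\log\Xi(S)|\le|S|$.

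Define
$$\phi(\Gamma)=\sum_{S\subset\Gamma}(-1)^{|\Gamma\setminus S|}\log\Xi(S).$$
Möbius inversion gives the required sum. Since $\Xi$ is multiplicative over mutually non-adjacent sets, $\phi$ vanishes on disconnected sets. It also vanishes whenever $a(j)=0$ for some $j\in\Gamma$. The Schwarz lemma, applied in each variable, now gives
$$|\phi(\Gamma)|\le|\Gamma|\,2^{|\Gamma|}(e\Delta a)^{|\Gamma|}\le(4e\Delta a)^{|\Gamma|}.\qquad∎$$
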